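\documentclass{amsart}
\usepackage{geometry,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\newcommand\KK{\mathbb{K}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fm{\mathfrak{m}}

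\title{Finite $p$-subgroups of Cremona groups in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Dolgachev conjectured that, in characteristic $p$, an element of $p$-power order of the Cremona group of rank $d$ has order at most $p^d$. We prove this up to a factor which depends only on $d$, in every rank and every positive characteristic. More generally, we show that any finite subgroup preserves a tower of separable fibrations with fibres of bounded degree. We also determine which families of finite $p$-groups embed in a single Cremona group.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about finite subgroups of the Cremona group $\Cr_d(k)=\Aut_k k(t_1,\dots,t_d)$ over a field $k$ of characteristic $p>0$, and above all about its $p$-subgroups. For $d=1$ this group is $\PGL_2(k)$. Beauville \cite{Be} classified its tame finite subgroups. Gouthier and Tossici \cite{GT} described the infinitesimal unipotent subgroup schemes of $\PGL_{2,k}$ and found that characteristic $2$ is exceptional.

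The translation by $1$ on Witt vectors of length $d$ has order $p^d$. Dolgachev conjectured that $\Cr_d(k)$ has no element of order $p^{d+1}$ \cite[Conjecture 37]{Do2}. This is clear for $d=1$, and he proved it for $d=2$ \cite{Do1}. For $d\ge 3$, to our knowledge, no bound valid for all $p$ was known (see \cite[\S 8]{Do3}). For instance, it was open whether every finite $2$-group embeds in $\Cr_3(\overline{\mathbb F}_2)$.

In characteristic zero, finite subgroups are controlled by the minimal model program and the boundedness of Fano varieties \cite{PS,Bi}. These tools are not available in arbitrary dimension in characteristic $p$; see \cite{CS} for surfaces. For infinitesimal group schemes there is no bound at all: Gouthier showed that the $p^n$-torsion of a supersingular elliptic curve acts faithfully and rationally on $\PP^1$ for every $n$ \cite{Go}.

We prove the following result, which applies in particular to $F=k(t_1,\dots,t_d)$.

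\begin{theo}\label{main}
For every $d\ge1$ there is an integer $N=N(d)\ge 2$ with the following property. Let $k$ be an algebraically closed field of positive characteristic and $Y$ a smooth projective separably rationally connected variety over $k$. Let $k\subseteq F\subseteq k(Y)$ be a field of transcendence degree $d$ such that $k(Y)/F$ is separable, and let $G$ be a finite group of $k$-automorphisms of $F$.
\begin{enumerate}[\upshape(1)]
\item There is a tower $k=F_0\subset\dots\subset F_s=F$ of regular extensions of $G$-stable fields, with $s\le d$, such that each $F_i$ contains a $G$-stable $F_{i-1}$-subspace of dimension at most $N$. This subspace identifies $F_i$ with the function field of a projective variety of degree at most $N$ over $F_{i-1}$.
\item $G$ has a normal series of length at most $d$ whose quotients embed in $\GL_N(k)$.
\end{enumerate}
\end{theo}

\begin{coro}\label{order}
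Let $k$ be any field of characteristic $p$. If $\Cr_d(k)$ contains an element of order $p^n$, then $n\le d\lceil\log_pN(d)\rceil$. In particular $p^n<N(d)^d\,p^d$.
\end{coro}

So Dolgachev's conjecture holds for all $p$ up to a constant depending only on $d$, and it holds as stated when $p\ge N(d)$. We do not obtain the sharp bound for the remaining primes, and we do not compute $N(d)$.

The \emph{Frattini length} of a finite $p$-group is the least length of a normal series with elementary abelian quotients.

\begin{coro}\label{frattini}
Let $k$ be algebraically closed of characteristic $p$. The members of a family of finite $p$-groups all embed in a single group $\Cr_d(k)$ if and only if their Frattini lengths are bounded.
\end{coro}

The proof uses neither resolution of singularities nor minimal models. As in the classical method of successive adjoints for plane Cremona groups, we start from an invariant birational linear system of least degree. By an argument of Musta\c t\u a and Schwede \cite{MS}, its Seshadri constant at a generic point cannot be large (\S\ref{sec:systems}).

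In characteristic zero, small Seshadri constants produce fibrations, by differentiating in families \cite{EKL,HK,AI}. In \S\ref{sec:fibration} we replace differentiation by the extraction of Frobenius roots, in the spirit of \cite{BMS}.

The main difficulty is that, for small $p$, the resulting fibration may be inseparable, and then we cannot apply induction to its base. In \S\ref{sec:inseparable} we attach to an inseparable fibration a divisor of negative degree which is almost effective. Adding it to our linear system makes the fibres smaller. This divisor is a global form of the defect of the canonical class under inseparable base change, studied by Tanaka \cite{Ta} and by Ji and Waldron \cite{JW}. The Theorem is proved in \S\ref{sec:proof} and the corollaries in \S\ref{sec:pgroups}.

\section{Linear systems at a generic point}\label{sec:systems}

From now on $k$ is algebraically closed of characteristic $p$, and $q$ denotes a power of $p$. Let $X$ be a normal projective variety of dimension $d\ge1$ with function field $F$. Divisors are Weil divisors. Determinants and canonical classes are computed outside closed subsets of codimension two.

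For $\QQ$-divisors we write $D\preceq D'$ if $D'-D$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor. Let $P$ be a big divisor, and let $D_0,\dots,D_l$ be divisors with $D_i\preceq m_iP$ for $i\ge1$, where $m_i\in\QQ_{\ge0}$. Then there is a constant $c$ such that, for integers $j_i\ge0$,
\begin{equation}\label{round}
H^0\Big(qP-D_0-\sum_{i\ge1} j_iD_i\Big)\ne0\qquad\text{whenever } q\ge c+\sum_{i\ge1} j_im_i .
\end{equation}
Indeed, we may reduce the $j_i$ modulo a sufficiently divisible integer. Then we use that, for any divisor $D$, we have $H^0(nP-D)\neq 0$ for all large $n$.

A \emph{system} is a nonzero finite-dimensional $k$-subspace $S\subseteq F$. It is \emph{birational} if the ratios of its elements generate $F$. We denote by $[S]$ the least divisor such that $S\subseteq H^0([S])$. Thus $[S]\succeq0$ and $[SS']=[S]+[S']$. We set $S^{[q]}=\{s^q\mid s\in S\}$. We let $\overline{S^m}$ be the system of all $f$ such that $v(f)\ge m\min v(S)$ for every valuation $v$ of $F/k$. The equality $[\overline{S^m}]=m[S]$ holds on $X$, and also on any normal projective variety whose function field contains $F$.

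Fix an algebraically closed field $\KK$ of infinite transcendence degree over $k$, and write $S_\KK=\KK\otimes_kS$. A \emph{generic point} is a point $x\in X(\KK)$ given by a $k$-embedding $F\to\KK$. All generic points are conjugate under $\Aut(\KK/k)$. The local ring $(\cO_x,\fm_x)$ of $X_\KK$ at such a point is regular, and the elements of $F^\times$ are units in it. We have
\begin{equation}\label{frob}
\cO_x/\fm_x^{[q]}=\KK\otimes_{F^q}F,\qquad\qquad \fm_x^{(a+d)q}\subseteq(\fm_x^{a+1})^{[q]}\quad(a\ge0).
\end{equation}
Let $\Gamma\subseteq X_\KK$ be an integral curve through a generic point. We write $\deg_\Gamma S$ for the degree of the line bundle generated by $S$ on the normalization of $\Gamma$. For an ideal $\fc$ with finite zero set, $e(\fc,\Gamma)$ is the degree of the divisor which $\fc$ cuts on this normalization. So $e(\fm_x,\Gamma)=\mult_x\Gamma$.

The first lemma is the usual Seshadri criterion.

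\begin{lemm}\label{seshadri}
Let $\fc\subseteq\cO_{X_\KK}$ be an ideal whose zero set is a nonempty finite set of generic points, and let $\lambda>0$ be rational. Suppose that $\deg_\Gamma S\ge\lambda\,e(\fc,\Gamma)$ for every curve $\Gamma$ meeting this set. Then, for $m$ large and $j\le\lambda m/2$, the map $(\overline{S^m})_\KK\to\cO/\fc^j$ is surjective.
\end{lemm}
\begin{proof}
Replace $X$ by the normalized graph of $S$. Then $D=[S]$ is base point free and $H^0(mD)=\overline{S^m}$. No curve through a generic point is contracted, so $D\sim_\QQ A+D'$ with $A$ ample and $D'$ effective, both defined over $k$.

Let $E$ be the exceptional divisor of the blow-up of $\fc$. By hypothesis $D-\lambda E$ is nef, and $A-\eta E$ is ample for small $\eta>0$. A convex combination gives an ample $\QQ$-divisor $D-\theta D'-\lambda'E$ with $\theta>0$ and $\lambda'>\lambda/2$. Since $D'$ misses the generic points, Serre vanishing gives surjectivity onto $\cO/\fc^{\lambda'm}$ for $m$ large and divisible. Multiplying by powers of an element of $S$ we get the other values of $m$.
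\end{proof}

Let $k\subseteq L'\subseteq F$ be a subfield and let $\rho=\dim_{L'}L'S$. The \emph{Pl\"ucker system} $\Pl_{L'}(S)\subseteq L'$ is spanned over $k$ by the determinants of the $\rho$-tuples of elements of $S$ in a fixed basis of $L'S$. If $S'\subseteq S$, then $\Pl_{L'}(S)$ contains a nonzero multiple of $\Pl_{L'}(S')$.

If $F^q\subseteq L\subseteq F$, let $X_L$ be the normalization of $X^{(q)}$ in $L$. We denote by $K_L$ the pull-back to $X$ of a canonical divisor of $X_L$. Thus $K_{F^q}\sim qK_X$.

\begin{lemm}\label{plucker}
Let $F^q\subseteq L'\subseteq L\subseteq F$ and $\rho=[L:L']$. If $S\subseteq L$ spans $L$ over $L'$, then
$$[\Pl_{L'}(S)]\preceq\rho\Big([S]+\tfrac12(K_{L'}-K_L)\Big).$$
\end{lemm}
\begin{proof}
In codimension one, $f\colon X_L\to X_{L'}$ is a finite flat morphism of smooth varieties. For a divisor $D$ on $X_L$ we have $f^*\det f_*\cO(D)\sim\rho D+f^*\det f_*\cO$, because the norm of $L/L'$ is the $\rho$-th power. By duality, $f_*\cO(K_{X_L}-f^*K_{X_{L'}})$ is the dual of $f_*\cO$. Hence $2f^*\det f_*\cO\sim\rho(f^*K_{X_{L'}}-K_{X_L})$. Finally, $\Pl_{L'}(S)$ consists of sections of $\det f_*\cO([S])$.
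\end{proof}

Part (2) of the next lemma is the argument of \cite{MS}, written for Weil divisors.

\begin{lemm}\label{adjoint}
Let $M\ge1$ be an integer. Suppose that $\deg_\Gamma S\ge M\mult_x\Gamma$ for every generic point $x$ and every curve $\Gamma$ through $x$. Then
\begin{enumerate}[\upshape(1)]
\item $K_X+\frac{9d}{M}[S]\succeq0$;
\item if $D$ is a divisor with $\frac{9d}{M}[S]\preceq D$, then $H^0(K_X+D)$ is birational.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Let $q$ be large and $m=\lceil 2dq/M\rceil$. By Lemma \ref{seshadri} and \eqref{frob}, $\overline{S^m}$ spans $F$ over $F^q$. Lemma \ref{plucker} gives $m[S]+\frac{q-1}{2}K_X\succeq0$.

(2) Let $x\ne y$ be generic points, $\fc=\fm_x\fm_y$ and $m=\lceil4(d+1)q/M\rceil$. For $q$ large, Lemma \ref{seshadri} with $\lambda=M/2$ shows that $(\overline{S^m})_\KK$ surjects onto $\cO/(\fc^2)^{[q]}$. By \eqref{round}, $H^0(K_X+qD)$ contains a nonzero multiple of $\overline{S^m}$, so it has the same property.

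The iterated Cartier operator $\cO(K_X+qD)\to\cO(K_X+D)$ is surjective at $x$ and $y$, and it sends multiples of $(\fc^2)^{[q]}$ to multiples of $\fc^2$. So $H^0(K_X+D)_\KK$ surjects onto $\cO/\fc^2$. A system which separates generic points, and tangent vectors at them, is birational.
\end{proof}

\section{Fibrations with fibres of bounded degree}\label{sec:fibration}

In this section and the next, $H$ is a divisor such that $H^0(H)$ is birational. Choose $v_0,\dots,v_d\in H^0(H)$ such that the $\xi_i=v_i/v_0$ form a separating transcendence basis, and let $H_0=H+\operatorname{div}v_0\ge0$. The form $\omega=\mathrm d\xi_1\wedge\dots\wedge\mathrm d\xi_d$ has poles bounded by $2dH_0$. Therefore
$$P_0:=K_X+(2d+1)H\succeq H .$$
We fix a divisor $P$ such that $P_0\preceq2P$. Then $P$ is big and $K_X\preceq2P$. We set
$$U=H^0(H)\cdot H^0(P+K_X+2dH).$$
We say that a system $S$, and any element of $S_\KK$, has \emph{level} $m\in\QQ_{>0}$ if $[S]\preceq mP$. Every system has some level. The next lemma shows that $U\neq 0$, so $U$ is a birational system of level $3$.

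\begin{lemm}\label{roots}
Let $S_1,\dots,S_l$ be systems of levels $m_1,\dots,m_l$. There is $c\ge1$ with the following property. If $q\ge c+\sum j_im_i$, there is $e\in F^\times$ such that every element of $(S_1^{j_1}\cdots S_l^{j_l})_\KK$ has the form
$$e\sum_{\alpha\in\{0,\dots,q-1\}^d}\xi^\alpha s_\alpha^q\qquad\text{with } s_\alpha\in U_\KK .$$
\end{lemm}
\begin{proof}
By \eqref{round} it suffices to treat $s\in H^0(qP)_\KK$. Write $s=\sum\xi^\alpha s_\alpha^q$ with $s_\alpha\in\KK(X)$. The iterated Cartier operator sends $s\prod_i\xi_i^{q-1-\alpha_i}\omega$ to $s_\alpha\omega$. The first form has poles bounded by $q(P+2dH_0)$, so the second has poles bounded by $P+2dH_0$. Hence all the $s_\alpha$ lie in $e'U_\KK$ for a fixed $e'\in F^\times$.
\end{proof}

At a generic point $x$, the $\xi^\alpha$ form a basis of $\cO_x$ over $\cO_x^q$. So, for an ideal $J\subseteq\cO_x$, the sum $\sum\xi^\alpha s_\alpha^q$ lies in $J^{[q]}$ if and only if every $s_\alpha$ lies in $J$.

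\begin{defi}
Let $x$ be a generic point and $a\ge0$ an integer. We denote by $B_a(x)$ the set of common zeros of all $s\in U_\KK$ with $\ord_xs>a$. It is taken in a fixed dense open subset of $X$ on which the elements of $U$ are regular. We set $r(a)=\dim_xB_a(x)$ and $a^+=(a+d)(a+3)$.
\end{defi}

The sets $B_a(x)$ contain $x$ and increase with $a$. The number $r(a)$ does not depend on $x$.

\begin{lemm}\label{propagate}
Let $x$ and $y\in B_a(x)$ be generic points. If $s\ne0$ has level $m$, then
$$\ord_xs\le(a+d)(m+\ord_ys).$$
In particular $B_a(y)\subseteq B_{a^+}(x)$.
\end{lemm}
\begin{proof}
Apply Lemma \ref{roots} to $s^j$, where $q$ is large and $j=\lfloor(q-c)/(m+\ord_ys)\rfloor$. Since $\ord_ys^j<q$, some $s_\alpha$ does not vanish at $y$. Since $y\in B_a(x)$, this $s_\alpha$ is not in $\fm_x^{a+1}$. So $s^j\notin(\fm_x^{a+1})^{[q]}$, and \eqref{frob} gives $j\ord_xs<(a+d)q$. Now let $q\to\infty$. The last assertion is the case $s\in U_\KK$, $m=3$.
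\end{proof}

\begin{lemm}\label{fibration}
Suppose that $r(a)=r(a^+)=r$. Then $B_a(x)$ has a unique irreducible component $W_x$ through $x$. There is a field $k\subseteq Z\subseteq F$, algebraically closed in $F$, such that $W_x$ is the locus of $x$ over the algebraic closure of $x(Z)$. In particular $F/Z$ has transcendence degree $r$. Any automorphism of $X$ which preserves $U$ preserves $Z$.
\end{lemm}
\begin{proof}
Let $W$ be an $r$-dimensional component of $B_a(x)$ through $x$. It is also a component of $B_{a^+}(x)$. Let $y\in W$ be generic over $\overline{k(x)}$. It specializes to $x$, so it is a generic point of $X$, and $B_{a^+}(x)$ coincides with $W$ near $y$.

By Lemma \ref{propagate}, every component of $B_a(y)$ through $y$ lies in $W$. One of them has dimension $r$, so $W$ is the only one. Since all generic points are conjugate, uniqueness follows, and $W=W_y$.

By uniqueness, the field of definition of $W$ lies in the perfect closure of $k(y)$. It also lies in $\overline{k(x)}$, so $y$ is generic on $W$ over it. We take for $Z$ the set of elements of $F$ whose value at $y$ is algebraic over this field. The construction depends only on $U$.
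\end{proof}

Thus $W=W_x$ is the reduced geometric generic fibre of the fibration defined by $Z$. It is smooth at $x$, and $W_y=W$ for every generic point $y\in W$. An element of $F$ is constant on $W$ if and only if it lies in $Z$. The system $U$ maps $W$ birationally onto a projective variety, whose degree we denote by $\delta$.

\begin{prop}\label{degree}
Let $M\ge15d(a+d)$ be an integer such that $r(a)=r(M^+)=r$. Then
\begin{enumerate}[\upshape(1)]
\item $\deg_\Gamma U\ge M\mult_x\Gamma$ for every curve $\Gamma$ through $x$ which is not contained in the closure of $W$;
\item $\dim U_\KK|_W\le\binom{a+d}{d}$ and $\delta\le6^d\,d!\binom{a+d}{d}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma \ref{fibration}, $W$ is the only component of $B_M(x)$ through $x$. So some $s\in U_\KK$ with $\ord_xs>M$ does not vanish on $\Gamma$.

(2) The first bound holds because $W\subseteq B_a(x)$. For the second, let $(\cO,I)$ be the local ring of $X_\KK$ along $W$. The elements $s\in U_\KK$ with $\ord_xs>M$ generate an $I$-primary ideal $\fa$, say $I^b\subseteq\fa$. Lemma \ref{propagate} gives $\fa\subseteq I^{12d}$.

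For $q$ large, let $l$ be maximal such that $\fa^l\not\subseteq I^{[q]}$. Then $l<q/12$. Take a product of $l$ of the above generators which is not in $I^{[q]}$. Multiplying it by a monomial of degree less than $b$ in fixed generators of $I$, we get $\sigma\notin I^{[q]}$ with $I\sigma\subseteq I^{[q]}$. We can arrange that $\sigma\in(U^lS^b)_\KK$ for a system $S$ independent of $q$.

Let $j=\lfloor q/6\rfloor$. Since $3(l+j)\le3q/4$, Lemma \ref{roots} gives $e\in F^\times$ such that, for all $s\in U^j_\KK$,
$$e^{-1}\sigma s=\sum\xi^\alpha s_\alpha^q\qquad\text{with } s_\alpha\in U_\KK.$$
The $\xi^\alpha$ form a basis of $\cO/I^{[q]}$ over $\KK(W)^q$. Multiplication by $e^{-1}\sigma$ embeds $\KK(W)$ in this space as a subspace of dimension $q^r$. So there are $q^r$ indices $\alpha$ such that the corresponding $s_\alpha|_W$ determine $s|_W$. Hence $\dim U^j_\KK|_W\le q^r\binom{a+d}{d}$. The left-hand side is asymptotic to $\delta j^r/r!$.
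\end{proof}

\section{Inseparable fibrations}\label{sec:inseparable}

We keep the hypotheses of Proposition \ref{degree} and suppose that $F/Z$ is not separable. Then $r\ge1$, and $Z$ has transcendence degree $n=d-r\ge1$. We write $\Fr$ for the absolute Frobenius of $X$. This section is devoted to the following statement.

\begin{prop}\label{key}
There is an integer $c=c(a,d)$ such that, if $M\ge c$, there is a divisor $\Delta$ on $X$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item $\Delta\preceq\det\cN$ for a nonzero subsheaf $\cN$ of some $\Fr^{e*}\Omega_X$. If a finite group acts on $X$ and preserves $U$, then $\Delta$ can be chosen invariant.
\item There are a rational number $\nu>0$, a system $\Pi$, an element $s\in\Pi_\KK$ and a generic point $y\in W$ such that
$$[\Pi]\preceq\nu\Big(\Delta+\frac cMP\Big),\qquad s(y)\ne0,\qquad\ord_xs\ge\nu/c .$$
In particular $\Delta+\frac cMP\succeq0$.
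\end{enumerate}
\end{prop}

It is essential for the application that $\Delta$ has integer coefficients.

We set $L_q=ZF^q$, $X_q=X_{L_q}$ and $K_q=K_{L_q}$. Since $L_{pq}=ZL_q^p$, we have $[L_q:L_{pq}]\ge p^r$, with equality if and only if $L_q/Z$ is separable. This is the case exactly for $q\ge q_0$, for some $q_0\ge p$.

Let $T$ be a normal projective model of $Z$. All generic points $y\in W$ have the same image $\zeta\in T(\KK)$. Let $(R,\fm_R)$ be the local ring of $T_\KK$ at $\zeta$, and set $\fa_q(y)=R\cap\fm_y^{[q]}$. By \eqref{frob},
\begin{equation}\label{fibre}
R/\fa_q(y)=\KK\otimes_{F^q}L_q ,
\end{equation}
where $F^q$ is embedded in $\KK$ by $y$.

\begin{lemm}\label{local}
Let $u_1,\dots,u_r\in\fm_y$ restrict to local coordinates on $W$, and let $q\ge q_0$. Then $\fm_y^{[q]}$ is generated by $\fa_q(y)$ and the $u_i^q$. Moreover $\fa_{q_0}(y)$ is generated by $n$ elements, and $\fa_q(y)=\fa_{q_0}(y)^{[q/q_0]}$.
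\end{lemm}
\begin{proof}
The local ring $\cO'$ of $(X_q)_\KK$ at the image of $y$ is generated by $R$ and $\cO_y^q$, and $\cO_y$ is flat over it. The ring $\KK\otimes_ZL_q$ is a domain, so its localization $\cO'/\fm_R\cO'$ is identified with $\cO_{W,y}^q$. Hence $\widehat{\cO'}=\widehat R[[u_1^q,\dots,u_r^q]]$.

Complete the $u_i$ to coordinates at $y$ by $t_1,\dots,t_n$. The case $q=q_0$ gives $g_j\in\widehat R$ such that $t_j^{q_0}\equiv g_j$ modulo the $u_i^{q_0}$. Then $\fm_y^{[q]}\widehat\cO_y=(g_j^{q/q_0},u_i^q)$. Contracting to $\widehat{\cO'}$ and then to $\widehat R$, we get $\fa_q(y)\widehat R=(g_j^{q/q_0})$.
\end{proof}

\begin{lemm}\label{variation}\leavevmode
\begin{enumerate}[\upshape(1)]
\item There is a generic point $y\in W$ such that $\fa_{q_0}(y)\ne\fa_{q_0}(x)$.
\item Suppose that $\ord_xg\le b\ord_yg$ for all nonzero $g\in R$ and all generic points $y\in W$. Then $q_0\le(db^2)^d$.
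\end{enumerate}
\end{lemm}
\begin{proof}
For $p\le q\le q_0$, let $\cK_q$ be the kernel of the surjection $\Omega_Z\otimes_ZL_q\to\Omega_{L_q/F^q}$. By \eqref{fibre}, its value $\cK_q(y)$ at $y$ is the image of $\fa_q(y)$ in $\fm_R/\fm_R^2$. We have $Z^pF^q=L_{q/p}^p$, and $L_{q/p}/Z$ is inseparable. So $[L_q:Z^pF^q]=p^d/[L_{q/p}:L_q]<p^n$, and $\cK_q\ne0$.

We claim that $\cK_q(y)$ varies with $y$. If not, $\cK_q=\cK\otimes_ZL_q$ for a nonzero subspace $\cK\subseteq\Omega_Z$. The annihilator of $\cK$ in $\Der(Z)$ consists of the derivations which extend to $F^q$-linear derivations of $L_q$. So it is closed under brackets and $p$-th powers. By Jacobson's correspondence it kills some $f\in Z\smallsetminus Z^p$. Then $\mathrm df\in\cK$, so $f\in Z^pF^q\subseteq F^p$. This is impossible, since $Z$ is algebraically closed in $F$. The claim is proved, and for $q=q_0$ it gives (1).

The spaces $\cK_q(y)$ decrease with $q$. Suppose that $p\le q'\le q''\le q_0$ and $\dim\cK_{q'}=\dim\cK_{q''}$. By the claim there are $y$ and $g\in\fa_{q''}(x)$ whose class is not in $\cK_{q'}(y)$. Then $\ord_xg\ge q''$ and $\ord_yg<dq'$, so $q''<bdq'$.

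A $p$-basis of $L_p/F^p$ is $p$-independent in $F$, so $\cK_p(y)$ is the kernel of $\fm_R/\fm_R^2\to\fm_y/\fm_y^2$. For $q'=q''=p$ we therefore have $\ord_yg=1$, whence $p\le b$. As $\dim\cK_q$ takes at most $n$ values, $q_0\le(pbd)^n\le(db^2)^d$.
\end{proof}

For $q\ge q_0$, let $\cQ_q$ be the torsion-free quotient of $\Omega_{X_q}$ with generic fibre $\Omega_{L_q/Z}$. It has rank $r$. We define the $\QQ$-divisor $\kappa_q$ so that $q\kappa_q$ is the pull-back to $X$ of a divisor of $\det\cQ_q$. Finally we set
$$\Delta=q_0(K_X-\kappa_{q_0}).$$

\begin{lemm}\label{canonical}
The divisor $\Delta$ satisfies Proposition \ref{key}(1). For $q_0\le q'\le q''$ we have $\kappa_{q'}\preceq\kappa_{q''}$ and
$$(q''-q')\kappa_{q'}\preceq K_{q''}-K_{q'}\preceq(q''-q')\kappa_{q''}.$$
\end{lemm}
\begin{proof}
Let $q_0=p^e$. The morphism $X_{q_0}\to X^{(q_0)}$ induces a generically surjective map from $\Fr^{e*}\Omega_X$ to the pull-back of $\cQ_{q_0}$. Its kernel $\cN$ has rank $n$, and $q_0K_X-\det\cN\preceq q_0\kappa_{q_0}$. Invariant representatives of $K_X$ and $\det\cQ_{q_0}$ exist by Hilbert's Theorem 90.

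In the same way, $X_{pq}\to X_q^{(p)}$ induces a generically bijective map from the pull-back of $\cQ_q^{(p)}$ to $\cQ_{pq}$. So $\kappa_q\preceq\kappa_{pq}$.

For the quotient $f\colon V\to V/\mathcal F$ of a smooth variety by a $p$-closed foliation, one has $f^*K_{V/\mathcal F}\sim K_V-(p-1)\det\mathcal F$ in codimension one \cite{Ek}. Since $X_{pq}=X_q/\cQ_q^\vee$, we get $K_{pq}-K_q\sim(pq-q)\kappa_q$. It remains to sum over $q'\le q<q''$.
\end{proof}

We now move the positivity of Proposition \ref{degree}(1) to the base.

\begin{lemm}\label{base}
There are a system $A\subseteq Z$, a power $q_1\ge q_0$ of $p$ and rational numbers $\mu>0$ and $0\le\theta\le\frac12$ such that
\begin{enumerate}[\upshape(1)]
\item $[A]\preceq\mu q_0\big(4dP-\theta(K_X-\kappa_{q_1})\big)$ on $X$;
\item $\deg_BA\ge\frac{\mu M}{c_1}\,e(\fa_{q_0}(y),B)$ for every generic point $y\in W$ and every curve $B\subseteq T_\KK$ through $\zeta$, where $c_1=d!\,\delta(4\delta)^d$.
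\end{enumerate}
\end{lemm}
\begin{proof}
Let $Q\ge8\delta^2$ be a power of $p$. Set $q_1=Qq_0$, $j=\lfloor Q/(2\delta)\rfloor$, $\mu=Q^{r+1}$ and
$$S=(U^j)^{[q_0]}\subseteq L_{q_0},\qquad A=\Pl_Z(S).$$

(1) We first check that elements $s_i^{q_0}\in S$ which are independent over $Z$ remain independent over $L_{q_1}$. Since $\KK\otimes_ZL_{q_0}$ embeds in $\cO_{W,x}$, the $s_i|_W$ are independent over $\KK$. Suppose that $\sum b_is_i^{q_0}=0$ is a nontrivial relation with $b_i\in L_{q_1}$. On $W$ the $b_i$ are $q_1$-th powers. So the nonzero function $\sum b_i(x)^{1/q_0}s_i|_W$ has order at least $Q$ at $x$. But it is a form of degree $j$ on a variety of degree $\delta$, and $j\delta<Q$. This contradicts B\'ezout's theorem.

Hence $A=\Pl_{L_{q_1}}(S)$. The system $(U^{rQ})^{[q_0]}$ contains a nonzero multiple of $S$. It spans $L_{q_0}$ over $L_{q_1}$, because $r$ ratios of elements of $U^{[q_0]}$, with a common denominator, form a separating transcendence basis of $L_{q_0}/Z$. Lemmas \ref{plucker} and \ref{canonical} give
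$$[A]\preceq Q^r\Big(3rq_1P+\tfrac12(q_1-q_0)\kappa_{q_1}\Big)=\mu q_0(3rP+\theta\kappa_{q_1}),\qquad\theta=\frac{Q-1}{2Q}.$$
Since $\theta K_X\preceq P$, this proves (1).

(2) Let $W'$ be the image under $U$ of the reduced fibre over a geometric generic point of $B$. It is a projective variety of dimension $r$ and degree $\delta$. Choose $u_1,\dots,u_r\in U_\KK$ general among the elements vanishing at $y$, and then choose $u_0,u_{r+1}\in U_\KK$ general.

The elements $u_1,\dots,u_r$ are local coordinates on $W$ at $y$, and they have at most $\delta$ common zeros on $W'$. So $(u_0^{q_0}:\dots:u_{r+1}^{q_0})$ maps $W'$ onto a hypersurface $\Phi=0$ of degree $\delta'\le\delta$, and the polynomial $\Phi(1,0,\dots,0,t)$ is nonzero. Since $L_{q_0}/Z$ is regular, $\Phi$ can be taken with coefficients in $\KK(B)$. Let $h$ be the degree of the line bundle which these coefficients generate on the normalization of $B$.

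The number $\deg_BA$ is the degree of the vector bundle generated by $S_\KK$ in $\KK(B)\otimes_ZL_{q_0}$. Consider the subsheaf generated by the monomials of degree $j$ in the $u_i^{q_0}$. The relations among these monomials are the multiples of $\Phi$, so this subsheaf has degree $\binom{j-\delta'+r+1}{r+1}h$. The quotient is globally generated, and $j-\delta\ge Q/(4\delta)$. Therefore
\begin{equation}\label{height}
\deg_BA\ge\frac{\mu h}{d!\,(4\delta)^d}.
\end{equation}

It remains to bound $h$ from below. Let $\Sigma$ be the germ at $y$ of the locus $u_1=\dots=u_r=0$. By Lemma \ref{local} and its proof, $\widehat R\to\widehat\cO_\Sigma$ is finite, its image contains all $q_0$-th powers, and $\fa_{q_0}(y)\cO_\Sigma=\fm_y^{[q_0]}\cO_\Sigma$. Let $\Gamma_i$ be the curves through $y$ which form the inverse image of $B$ in $\Sigma$. They dominate $B$, and every branch of $B$ at $\zeta$ lifts to a branch of some $\Gamma_i$ at $y$.

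Let $\sigma_i$ and $\iota_i$ be the separable and inseparable degrees of $\Gamma_i\to B$. Then $\sum\sigma_i\le\delta$. All ramification indices of the normalization of $\Gamma_i$ over that of $B$ are at least $\iota_i$. Hence
$$e(\fa_{q_0}(y),B)\le\sum_i\frac{q_0}{\iota_i}\mult_y\Gamma_i .$$
On $\Gamma_i$ the function $w=u_{r+1}/u_0$ has degree $\deg_{\Gamma_i}U$, which is at least $M\mult_y\Gamma_i$ by Proposition \ref{degree}(1). On the other hand $w^{q_0}$ is a root of $\Phi(1,0,\dots,0,t)$, so Gauss's lemma gives $q_0\deg w\le\sigma_i\iota_ih$. We obtain $M\,e(\fa_{q_0}(y),B)\le\delta h$. Together with \eqref{height}, this proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Only (2) remains. Put
$$D=K_X-\kappa_{q_1},\qquad A'=\frac{[A]}{\mu q_0},\qquad\varepsilon=\frac{5dc_1}{M}.$$
By Proposition \ref{degree}, $c_1$ is bounded in terms of $a$ and $d$. So we may suppose that $18d(a+d)\varepsilon\le1$.

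Let $y\in W$ be a generic point. We apply Lemma \ref{seshadri} to the system $A$ on $T$, with $\fc=\fa_{q_0}(x)\fa_{q_0}(y)$ and $\lambda=\mu M/(2c_1)$. By Lemma \ref{local} we have $\fc^{dq/q_0}\subseteq\fa_q(x)\cap\fa_q(y)$. Let $S_q=\overline{A^m}\subseteq Z$, where $m=\lceil2dq/(q_0\lambda)\rceil$. For $q$ large we get
\begin{equation}\label{fill}
(S_q)_\KK\twoheadrightarrow R/(\fa_q(x)\cap\fa_q(y)),\qquad[S_q]\preceq\varepsilon qA'.
\end{equation}

\emph{Step 1: the system $\Pi$.} By \eqref{fibre} and \eqref{fill}, $S_q$ spans $L_q$ over $F^q$. Let $\rho=[L_q:F^q]\le q^n$ and $\Pi=\Pl_{F^q}(S_q)$. Lemma \ref{canonical} gives $qK_X-K_q\preceq qD+(q_1\kappa_{q_1}-K_{q_1})$. The last term does not depend on $q$, so it is $\preceq2\varepsilon qP$ for $q$ large. By Lemma \ref{plucker},
$$0\preceq[\Pi]\preceq\frac{\rho q}{2}\big(D+2\varepsilon(A'+P)\big).$$
Combining this with Lemma \ref{base}(1), we get $A'\preceq4dP+\varepsilon(A'+P)$. So $A'\preceq9dP$. Since $D\preceq\Delta/q_0$, it follows that
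\begin{equation}\label{Pi}
[\Pi]\preceq\nu(\Delta+20dq_0\varepsilon P),\qquad\nu=\frac{\rho q}{2q_0}.
\end{equation}

\emph{Step 2: $q_0$ is bounded.} By Step 1, $S_q$ has level $9d\varepsilon q$. Let $g\in R$ be nonzero, and suppose that $\alpha=\ord_xg$ is greater than $\beta=\ord_yg$. Let $l=\lfloor(q-1)/\alpha\rfloor$. By \eqref{fill} there is $f\in(S_q)_\KK$ congruent to $g^l$ modulo both $\fm_x^q$ and $\fm_y^q$. Its orders at $x$ and $y$ are $l\alpha$ and $l\beta$. Lemma \ref{propagate} gives
$$l\alpha\le(a+d)(9d\varepsilon q+l\beta)\le\frac q2+(a+d)l\beta .$$
Letting $q\to\infty$ we find $\alpha\le2(a+d)\beta$. As $y$ was arbitrary, Lemma \ref{variation}(2) bounds $q_0$ in terms of $a$ and $d$.

\emph{Step 3: the element $s$.} Now take $y$ as in Lemma \ref{variation}(1), and $q$ large. The ideals $\fa_{q_0}(x)$ and $\fa_{q_0}(y)$ are distinct and have the same colength. By Lemma \ref{local} and the flatness of Frobenius on $R$, the image of $\fa_q(x)$ in $R/\fa_q(y)$ has length $\ell\ge(q/q_0)^n\ge\rho/q_0^n$.

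By \eqref{fill} there are $f_1,\dots,f_\rho\in(S_q)_\KK$ which give a basis of $R/\fa_q(y)$ and such that $f_1,\dots,f_\ell\in\fa_q(x)$. Let $s\in\Pi_\KK$ be their determinant in a basis of $L_q/F^q$. By \eqref{fibre}, $s(y)\ne0$ and the entries of the first $\ell$ rows vanish at $x$. These entries lie in $\KK\otimes_kF^q$, so they vanish there to order at least $q$. Thus $\ord_xs\ge\ell q\ge\nu/q_0^n$. With \eqref{Pi} and Step 2, this proves the Proposition.
\end{proof}

\section{Proof of the Theorem}\label{sec:proof}

Rational connectedness is used only through the following notion.

\begin{defi}
A \emph{positive degree} on a normal projective variety $X$ is a homomorphism $\gamma\colon\operatorname{Cl}(X)\to\ZZ$ which is nonnegative on effective divisors and satisfies $\gamma(\det\cN)<0$ for every $e\ge0$ and every nonzero subsheaf $\cN$ of $\Fr^{e*}\Omega_X$ on the smooth locus.
\end{defi}

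Such a $\gamma$ is monotone for $\preceq$, and $\gamma(K_X)<0$.

\begin{lemm}\label{model}
Let $F$ and $G$ be as in the Theorem. Then $F$ has a normal projective model $X$ on which $G$ acts regularly and which carries a positive degree.
\end{lemm}
\begin{proof}
The variety $Y$ is covered by a family of rational curves on which $T_Y$ is ample \cite[IV.3]{Ko}. On these curves $\Fr^{e*}\Omega_Y$ is a sum of line bundles of negative degree. So intersection with them is a positive degree $\gamma_Y$ on $Y$.

Take any normal projective model of $F$. By generic flatness, only finitely many prime divisors of $Y$ have an image of codimension at least two in it. Their valuations restrict to divisorial valuations of $F$, which appear as divisors on some higher model \cite[Lemma 2.45]{KM}. Let $X$ be the normalized join of the $G$-translates of this higher model.

Now every prime divisor of $Y$ dominates either $X$ or a prime divisor of $X$. So $\pi\colon Y\dashrightarrow X$ maps the complement of a closed subset of codimension two to the smooth locus of $X$. Hence $\pi^*$ is defined on $\operatorname{Cl}(X)$ and preserves effectivity. Since $\pi$ is separable, $\pi^*\Fr^{e*}\Omega_X\to\Fr^{e*}\Omega_Y$ is injective there. Therefore $\gamma_Y\circ\pi^*$ is a positive degree.
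\end{proof}

\begin{prop}\label{step}
For every $d\ge1$ there is an integer $N_d$ with the following property. Let $G$ be a finite group of automorphisms of a normal projective variety $X$ of dimension $d$ which carries a positive degree. Then there are a $G$-stable field $k\subseteq Z\subsetneq F$ and a $G$-stable birational system $U$ such that $F/Z$ is regular, $\dim_ZZU\le N_d$, and the projective variety over $Z$ defined by $ZU$ has degree at most $N_d$.
\end{prop}
\begin{proof}
Suppose not. For every integer $i\ge1$ choose $(k_i,X_i,G_i,\gamma_i)$ for which the conclusion fails with the bound $i$. Fix a nonprincipal ultrafilter on the set of indices. We omit $i$ from the notation. Assertions are meant for almost all $i$, and limits are taken along the ultrafilter.

Among the $G$-invariant divisors $H$ such that $H^0(H)$ is birational, choose one for which the integer $\gamma(H)\ge0$ is minimal. Choose $K_X$ invariant, and let $P_0=K_X+(2d+1)H$.

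Call a sequence of invariant divisors $E$ \emph{admissible} if, with $P=P_0+E$, we have
$$\gamma(E)\le0,\qquad P\succeq0,\qquad E+\varepsilon P\succeq0\ \text{ for every fixed rational }\varepsilon>0 .$$
The sequence $E=0$ is admissible. For admissible $E$ we have $P_0\preceq2P$, so \S\ref{sec:fibration} applies to $P$ and gives a $G$-stable system $U$. Let $r(E)=\max_a\lim r(a)$, where $a$ runs over the fixed nonnegative integers.

Choose an admissible $E$ for which $r=r(E)$ is minimal, and fix $a$ with $r(a)=r$. There is a sequence of integers $M\to\infty$ such that $r(M^+)=r$. So Proposition \ref{degree} applies. Let $Z$ and $W$ be the associated field and fibre. We distinguish three cases.

\emph{Case 1: $r=0$.} By Proposition \ref{degree}(1), Lemma \ref{adjoint} applies to $U$. Its first part gives $K_X+\frac{27d}{M}P\succeq0$. The divisor $D=H+K_X+E$ therefore satisfies
$$(2d+1)D=P+2d(K_X+E)\succeq\tfrac12P\succeq\tfrac16[U].$$
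By the second part, $H^0(K_X+D)$ is birational. But $K_X+D$ is invariant and $\gamma(K_X+D)<\gamma(H)$. This contradicts the choice of $H$.

\emph{Case 2: $r>0$ and $F/Z$ is separable.} Then $F/Z$ is regular, so its geometric generic fibre is $W$. By Proposition \ref{degree}(2), $\dim_ZZU$ and the degree are bounded independently of $i$. This contradicts the choice of the $X_i$.

\emph{Case 3: $F/Z$ is not separable.} Take $c,\Delta,\nu,\Pi,s,y$ from Proposition \ref{key}. Set
$$j=\lfloor\sqrt M\rfloor,\qquad E'=E+j\Delta,\qquad P'=P_0+E'=\Big(1-\frac{jc}{M}\Big)P+j\Big(\Delta+\frac cMP\Big).$$
Since $jc/M\to0$, we have $P'\succeq\frac12P$ and $P'\succeq\frac j\nu[\Pi]$. Moreover $\gamma(\Delta)<0$ and $j\Delta+\frac{jc}{M}P\succeq0$. So $E'$ is admissible. With respect to $P'$, the system $U$ has level $6$ and $s$ has level $\nu/j$.

Fix an integer $a'\ge0$, and let $B'_{a'}(x)$ be the set defined by $P'$. Let $W'$ be one of its components through $x$. By Lemma \ref{propagate} for $P'$, every element of $U_\KK$ of order greater than $6(a'+d)$ at $x$ vanishes at the generic points of $X$ lying on $W'$. These points are dense in $W'$. So near $x$ we have $W'\subseteq B_M(x)$, that is, $W'\subseteq W$.

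If $W'$ had dimension $r$, it would contain $y$. Lemma \ref{propagate} would then give
$$\nu/c\le\ord_xs\le(a'+d)\nu/j,$$
which is false because $j\to\infty$. So $\dim W'<r$. As $a'$ was arbitrary, $r(E')<r$. This contradicts the choice of $E$.
\end{proof}

We can now prove the Theorem, with $N=\max(2,N_1,\dots,N_d)$. Lemma \ref{model} and Proposition \ref{step} give the last step $Z\subset F$ of the tower. Since $k(Y)/Z$ is separable, we obtain (1) by induction on $d$, applied to the image of $G$ in $\Aut_k(Z)$.

Let $G_i$ be the subgroup of $G$ which fixes $F_i$ pointwise. These subgroups are normal in $G$. The quotient $G_{i-1}/G_i$ acts faithfully and $F_{i-1}$-linearly on the subspace given by (1), so it embeds in $\GL_N(F_{i-1})$. The entries of its matrices generate a finitely generated $k$-algebra. Specializing at a general $k$-point, we get an embedding in $\GL_N(k)$. This proves (2).\qed

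\section{Rational actions of $p$-groups on $\PP^d_k$}\label{sec:pgroups}

\begin{proof}[Proof of Corollary \ref{order}]
We may suppose that $k$ is algebraically closed. An element $g\in\GL_N(k)$ of $p$-power order is unipotent, so $g^q-1=(g-1)^q=0$ whenever $q\ge N$. Hence each of the at most $d$ quotients in Theorem \ref{main}(2) has order at most $p^{\lceil\log_pN\rceil}<pN$.
\end{proof}

Corollary \ref{frattini} follows from the next Proposition. Its second part is the standard Artin--Schreier construction; compare \cite{Le}.

\begin{prop}
Let $k$ be algebraically closed of characteristic $p$, and let $G$ be a finite $p$-group of Frattini length $\ell$.
\begin{enumerate}[\upshape(1)]
\item If $G$ embeds in $\Cr_d(k)$, then $\ell\le d\lceil\log_2N(d)\rceil$.
\item $G$ embeds in $\Cr_\ell(k)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A $p$-subgroup of $\GL_N(k)$ is conjugate into $1+\mathfrak n$, where $\mathfrak n$ is the algebra of strictly upper triangular matrices. The successive quotients of the subgroups $1+\mathfrak n^{2^i}$ are elementary abelian, so its Frattini length is at most $\lceil\log_2N\rceil$. The Frattini length is subadditive in extensions, and we conclude by Theorem \ref{main}(2).

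(2) We argue by induction on $\ell$, the case $\ell=0$ being trivial. Let $A$ be an elementary abelian normal subgroup such that $Q=G/A$ has Frattini length $\ell-1$. Then $Q$ acts faithfully on $F=k(t_1,\dots,t_{\ell-1})$. By the normal basis theorem, $F$ is a free $\mathbb F_p[Q]$-module of infinite rank. So $A$ embeds $Q$-equivariantly in $F$, and $H^2(Q,F)=0$. Hence $G$ embeds in $F\rtimes Q$. This group acts faithfully on $F(t_\ell)$, with $F$ acting by translations of $t_\ell$.
\end{proof}

\begin{rema}
The Theorem applies to every separably unirational variety, and so does the bound of Corollary \ref{order}. Thus, for every $p$, the least dimension of a \emph{separable} compression of a faithful representation of $\ZZ/p^n\ZZ$ tends to infinity with $n$. The essential dimension of $\ZZ/p^n\ZZ$, which is the subject of a conjecture of Ledet \cite{Le}, also allows inseparable compressions. Our argument says nothing about those.
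\end{rema}

\end{document}
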